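\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\LL{\mathcal L}
\def\BB{\mathcal B}
\def\II{\mathcal I}
\def\GG{\mathcal G}
\def\Ai{\operatorname{Ai}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\nw}[1]{|#1|_{\mathrm w}}
\newcommand{\ns}[1]{|#1|_{\mathrm s}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Sharp time of validity of the Prandtl expansion]{The sharp time of validity of the Prandtl expansion for small analytic data}
\author{Claude}
\date{Autonomous unpublished manuscript}

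\begin{document}

\begin{abstract}
We study the Navier-Stokes equations in the half plane, with the no-slip condition, small viscosity $\nu$, and a constant outer flow. The initial boundary layer is a perturbation of the error function, tangentially analytic with radius of order $\tau_0$. Its size is small but independent of $\nu$, and it need not be monotone or concave. We prove that the Prandtl equations describe the flow, uniformly in space, up to time $c_*(\tau_0^8/\nu)^{1/7}$. We also prove that this time is sharp. For some exponentially small data, and with no external force, a Tollmien-Schlichting wave invalidates the expansion before time $C_*(\tau_0^8/\nu)^{1/7}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathbf u=(u^\nu,v^\nu)$ solve the Navier-Stokes equations
\begin{align}
\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u+\nabla p^\nu=\nu\Delta\mathbf u,\qquad \nabla\cdot\mathbf u=0,\qquad \mathbf u|_{Y=0}=0,\qquad \mathbf u|_{Y=\infty}=(1,0)
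\label{NS}
\end{align}
in the half plane $\{(x,Y)\colon Y>0\}$. Prandtl's theory predicts that, as a function of $y=Y/\sqrt\nu$, the component $u^\nu$ is close to the solution of
\begin{align}
\begin{split}
&\partial_tu^P+u^P\partial_xu^P+v^P\partial_yu^P=\partial_y^2u^P,\qquad \partial_xu^P+\partial_yv^P=0,\\
&u^P|_{y=0}=v^P|_{y=0}=0,\qquad u^P|_{y=\infty}=1.
\end{split}
\label{P}
\end{align}
Both systems are solved exactly by the Rayleigh layer
\[
U(t,y)=\Phi(y/\sqrt t),\qquad \Phi(z)={\rm erf}(z/2).
\]
We prescribe data at $t=1$. For \eqref{P} we take $u^P=U+u_0$, where $u_0$ vanishes at $y=0$ and $y=\infty$, and
\[
\|u_0\|_{\tau_0}:=\big\|e^{y^2/8}e^{2\tau_0|D_x|}\partial_yu_0\big\|_{L^2_{x,y}}<\infty .
\]
For \eqref{NS} we take the corresponding perturbation of finite energy,
\begin{align}
(u^\nu,v^\nu)|_{t=1}=(U+\partial_y\psi_0,-\sqrt\nu\,\partial_x\psi_0),\qquad \psi_0=\int_0^ye^{-\sqrt\nu|D_x|(y-y')}u_0(\cdot,y')\,dy'.
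\label{data}
\end{align}
It obeys the no-slip condition and differs from $(U+u_0,0)$ by $O(\sqrt\nu)$. We write $(u^\nu,v^\nu)$ for the unique global solution in the energy class around $(U,0)$.

Our main result is that $u^P$ approximates $u^\nu$ for a time of order $\nu^{-1/7}$, and in general no longer.

\begin{theorem}[\bf Validity of the expansion]\label{thm:1}
There is a universal constant $c_*>0$ with the following property. Given $\tau_0>0$ and $\gamma\in(0,1/2)$, there are positive constants $\eps_*$ and $C_m$, $m\ge0$, such that if $\|u_0\|_{\tau_0}\le\eps\le\eps_*$, then \eqref{P} has a global tangentially analytic solution with
\begin{align}
\|\partial_x^m(u^P-U)(t)\|_{L^\infty}\le C_m\eps\,t^{-3/2},\qquad t\ge1,
\label{decay}
\end{align}
and for all $\nu\in(0,1]$,
\begin{align}
\|\partial_x^m(u^\nu-u^P)(t)\|_{L^\infty}+\|\partial_x^mv^\nu(t)\|_{L^\infty}\le C_m\eps\,\nu^\gamma t^{-3/2},\qquad 1\le t\le c_*\Big(\frac{\tau_0^8}{\nu}\Big)^{1/7}.
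\label{conv}
\end{align}
\end{theorem}

\begin{theorem}[\bf Breakdown of the expansion]\label{thm:2}
There are universal constants $C_*,c>0$ with the following property. For every $\tau_0>0$ there are a sequence $\nu\to0$, real data $u_0=u_0^\nu$, and times $t_\nu$ such that
\[
\|u_0^\nu\|_{\tau_0}\le\exp\big(-c(\tau_0/\nu)^{2/7}\big),\qquad t_\nu\le C_*\Big(\frac{\tau_0^8}{\nu}\Big)^{1/7},
\]
and the corresponding solutions of \eqref{NS} and \eqref{P} obey
\begin{align}
\|\partial_x^m(u^\nu-u^P)(t_\nu)\|_{L^\infty}\ge c_m\,\nu^{(3-2m)/7}
\label{fail}
\end{align}
for every $m\geq0$ and all small $\nu$ in the sequence. Here $c_m>0$ depends only on $m$ and $\tau_0$.
\end{theorem}

Thus at time $t_\nu$ the error is much larger than $\sqrt\nu$, and $\partial_x^2u^\nu$ is unbounded as $\nu\to0$. Meanwhile $u^P$ stays exponentially close to $U$ for all time.

\begin{remark}[\bf Scope of the results]
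If $g_0=\partial_yu_0+\frac y2u_0$, then $\|u_0\|_{\tau_0}\le\sqrt2\,\|g_0\|_{X_{2\tau_0,1/2}}$, in the notation of Ignatova and Vicol~\cite{IV16}. So Theorem~\ref{thm:1} applies to small data in their space, including profiles which are not monotone. An outer velocity $\kappa\ne0$ is reduced to $\kappa=1$ by scaling. The time becomes $\tau_0^{8/7}|\kappa|^{-6/7}\nu^{-1/7}$, and $\eps_*$ then depends on $\kappa$. In Theorem~\ref{thm:2} the data depend on $\nu$. We do not claim that the amplitude $\nu^{3/7}$ is optimal, nor that the inviscid limit fails in $L^2$.
\end{remark}

\subsection{The Prandtl expansion on short time intervals}
Sammartino and Caflisch~\cite{SC98} justified the expansion for analytic data, and Maekawa~\cite{Mae14} did so for vorticity supported away from the wall. See also~\cite{NN18,KVW20} for the inviscid limit. For concave layers, G\'erard-Varet, Maekawa, and Masmoudi~\cite{GMM18,GMM20} proved stability under Gevrey-$3/2$ perturbations whose size is a power of $\nu$; see also~\cite{CWZ22}. These results hold on a time interval which does not grow as $\nu\to0$.

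In Sobolev spaces the expansion is unstable. Grenier~\cite{Gre00} showed this for profiles which are unstable for the Euler equations. Grenier, Guo, and Nguyen~\cite{GGN16} constructed Tollmien-Schlichting waves, which destabilize concave profiles as well. Nonlinear instabilities were obtained from these waves in~\cite{GN17,BG24}, with the help of an external force.

\subsection{The long time behavior of the boundary layer}
For analytic data of size $\eps$, Zhang and Zhang~\cite{ZZ16} solved the Prandtl equations up to time $\eps^{-4/3}$. Ignatova and Vicol~\cite{IV16} reached the time $\exp(\eps^{-1}/\log\eps^{-1})$ near the Rayleigh layer. Paicu and Zhang~\cite{PZ21} obtained global solutions for a small decaying outer flow, and \cite{WWZ21} treats small Gevrey-$2$ data. For the monotone theory see~\cite{XZ04,JLY26}.

A stated motivation of~\cite{IV16} is the inviscid limit. However, none of these works says whether a long lived Prandtl solution still describes a Navier-Stokes flow. Theorems~\ref{thm:1} and~\ref{thm:2} answer this question near the Rayleigh layer. The global solution of \eqref{P} needed to pose the question is the case $\nu=0$ of our construction.

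In the formal theory of the flat plate, decaying boundary layer modes~\cite{LR60} turn into Tollmien-Schlichting waves far downstream~\cite{Gol83}. Theorem~\ref{thm:2} rests on the analogous process in time.

\subsection{The time scale $\nu^{-1/7}$}
As the layer thickens, the frequency $k$ crosses the lower neutral curve when $|k|\approx\nu^{-3/8}t^{-5/8}$. After that it is amplified by $\exp(c(t/\nu)^{1/4})$. Its initial size is $e^{-\tau_0|k|}$, and the two exponents balance when $\nu t^7\approx\tau_0^8$.

Theorem~\ref{thm:1} follows from one linear estimate, Theorem~\ref{thm:lin}. It says that the linearized Navier-Stokes flow decays like the heat flow and loses at most $C(\nu t^7)^{1/8}$ of its analyticity radius. Since $\eps$ is independent of $\nu$, this estimate must not lose any derivative or any power of $\nu$. We first write the equations as a Dirichlet problem, using an unknown modeled on Ukai's formula~\cite{Uka87}. Below the neutral curve we use a Navier-Stokes version of the good unknown of~\cite{MW15,IV16}, and a hypocoercive estimate in the spirit of~\cite{GGaN09}. Above it we use the concavity of $U$. There we follow the strategy of~\cite{GMM20}: a weighted vorticity estimate with an artificial boundary condition, followed by a correction at the wall.

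For Theorem~\ref{thm:2}, an unstable eigenvalue is not enough. The solution first decays for a long time, and we must show that the unstable mode is still excited afterwards. We continue the parameters of the linear problem to complex values. For some of these values the equation preserves positivity, which gives a lower bound. Sharp upper bounds and subharmonicity then carry this lower bound back to physical parameters. This step is reminiscent of Herman's method for Lyapunov exponents~\cite{Her83}. The passage to the nonlinear problem is a variant of Grenier's scheme~\cite{Gre00}.

\subsection*{Organization of the paper}
Section~\ref{sec:2} introduces the unknowns and the norms, and states the linear estimate. That estimate is proven in Section~\ref{sec:3}. Theorem~\ref{thm:1} is proven in Section~\ref{sec:4}, and Theorem~\ref{thm:2} in Section~\ref{sec:5}.

\section{The unknowns, function spaces, and the main linear estimate}\label{sec:2}

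Throughout, $0\le\nu\le1$. The constants in Sections~\ref{sec:2} and~\ref{sec:3} are universal. Write $(u^\nu,v^\nu)=(U+\partial_y\psi,-\sqrt\nu\partial_x\psi)$ and $\omega=(\partial_y^2+\nu\partial_x^2)\psi$. Then \eqref{NS} reads
\[
\partial_t\omega+U\partial_x\omega-\partial_y^2U\,\partial_x\psi-(\partial_y^2+\nu\partial_x^2)\omega=\partial_x\psi\,\partial_y\omega-\partial_y\psi\,\partial_x\omega,\qquad \psi|_{y=0}=\partial_y\psi|_{y=0}=0 .
\]
With $f(x)=\int\hat f(k)e^{ikx}dk$, we set
\[
s=\log t,\quad z=\frac y{\sqrt t},\quad K=kt,\quad \alpha=|k|\sqrt{\nu t},\quad \hat\psi=\sqrt t\,\Psi,\quad \hat\omega=\frac{\Omega}{\sqrt t},\quad \LL=\partial_z^2+\frac z2\partial_z .
\]
Note that $\partial_sK=K$, $\partial_s\alpha=\alpha/2$, and $\alpha=(\nu/t)^{1/2}|K|\le|K|$.

\subsection{Reduction to a Dirichlet problem}
Our basic unknown is $q=\partial_z\Psi+\alpha\Psi$. It determines
\begin{align}
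\Omega=\partial_zq-\alpha q,\qquad \Psi=\int_0^ze^{-\alpha(z-z')}q\,dz',\qquad \Pi:=2\int_z^\infty e^{-\alpha(z'-z)}\Phi'\Psi\,dz'.
\label{diag}
\end{align}
The vorticity equation becomes
\begin{align}
&\partial_s\Omega+iK(\Phi\Omega-\Phi''\Psi)=(\LL+\tfrac12-\alpha^2)\Omega+Q(q,q),\label{Om}\\
&Q(q_1,q_2)(k)=i\int lt\,\big(\Psi_1(l)\,\partial_z\Omega_2(k-l)-\Omega_1(l)\,\partial_z\Psi_2(k-l)\big)\,dl.\notag
\end{align}
On decaying functions the inverse of $\partial_z-\alpha$ is $\II F=-\int_z^\infty e^{-\alpha(z'-z)}F\,dz'$. If $\BB q=\Phi q-\Phi'\Psi+\alpha\Pi$, then $(\partial_z-\alpha)\BB q=\Phi\Omega-\Phi''\Psi$. Hence \eqref{NS} and \eqref{data} take the form
\begin{align}
\partial_sq+iK\BB q=(\LL-\alpha^2)q+\II Q(q,q),\qquad q|_{z=0}=0,\qquad q|_{s=0}=\hat u_0 .
\label{q}
\end{align}
For $\nu=0$ this is the Prandtl system, and $q$ is the Fourier transform of $u^P-U$.

We denote by $S(s,s')F$ the solution at time $s$ of the linear part of \eqref{q} which equals $\II F$ at time $s'$. This datum need not vanish at $z=0$. We always write $\theta=s-s'$, and $t',K'$ for the values of $t,K$ at time $s'$.

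\subsection{Norms with Gaussian weights}
Let $\varrho=\min(z,1)$, $\jb z=(1+z^2)^{1/2}$, and
\[
\|f\|^2=\int_0^\infty|f|^2e^{z^2/4}dz,\qquad [f]=\|f\|_{L^\infty}+\|\varrho\,\partial_zf\|.
\]
Integrating $|f|^2\partial_z(ze^{z^2/4})$ by parts shows that $\|\jb zf\|\lesssim[f]\lesssim\|\partial_zf\|$ for decaying $f$. We use a weak and a strong norm,
\[
\nw q=[q]+\alpha\|\varrho q\|,\qquad \ns q=[\partial_zq]+\alpha[q].
\]
The weak norm stays bounded on thin sublayers at the wall. We have
\begin{align}
\nw{\II F}+\alpha\|\II F\|\lesssim\|F\|,\qquad \nw q+\|\Omega\|\lesssim\ns q .
\label{elem}
\end{align}
Moreover $|\Psi|\lesssim\varrho[q]$ and $|\partial_z\Psi(z)|\le2\sup_{[0,z]}|q|$. If $q(0)=0$, the last quantity is at most $C\varrho\ns q$. So when $q_2$ vanishes at the wall,
\begin{align}
\|Q(q_1,q_2)(k)\|\lesssim\int|l|t\,\nw{q_1(l)}\,\ns{q_2(k-l)}\,dl .
\label{bil}
\end{align}

On the whole line, $e^{\theta\LL}$ has the kernel
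\begin{align}
\frac{e^{-\theta/2}}{\sqrt{4\pi a}}\exp\Big(-\frac{(z-e^{-\theta/2}z')^2}{4a}\Big),\qquad a=1-e^{-\theta}.
\label{ker}
\end{align}
Since $z^2\le z'^2+(z-e^{-\theta/2}z')^2/a$, conjugation by $e^{z^2/8}$ costs only half of this Gaussian. By odd extension and Young's inequality, the Dirichlet semigroup obeys
\begin{align}
\|\partial_z^je^{\theta\LL}f\|\lesssim\theta^{-j/2}\|f\|,\qquad [\partial_z^je^{\theta\LL}f]\lesssim\theta^{-j/2}[f],\qquad 0\le j\le2,\quad\theta\le2 .
\label{heat}
\end{align}
For the second bound, write $\varrho(z)=\varrho(e^{-\theta/2}|z'|)+O(|z-e^{-\theta/2}z'|)$ and integrate the first part once by parts. The ground state of $\LL$ is $ze^{-z^2/4}$, so also $\|e^{\theta\LL}f\|\le e^{-\theta}\|f\|$ for all $\theta\geq0$.

\subsection{The linearly-good unknown}
For a solution of the linear part of \eqref{q}, set
\[
g=\Omega+\frac z2q,\qquad p=iK,\qquad B=-p\alpha,\qquad A=|\alpha||p|^{1/3}.
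\]
The lower neutral curve corresponds to $A\approx1$. From $\Phi''=-\frac z2\Phi'$ we get $(\partial_z+\frac z2-\alpha)\BB q=\Phi g+\alpha\frac z2\Pi$. At the wall, \eqref{q} gives $\partial_z^2q=p\alpha\Pi$. Therefore
\begin{align}
\partial_sg+p\Phi g=(\LL-\tfrac12-\alpha^2)g+B\frac z2\Pi-\alpha q,\qquad (\partial_z+\alpha)g|_{z=0}=-B\,\Pi|_{z=0}.
\label{g}
\end{align}
Here $\Pi=\Pi[g]$ is given by \eqref{diag} and
\begin{align}
q(z)=\int_{[0,z]}e^{\alpha(z-z')-(z^2-z'^2)/4}g(z')\,dz'.
\label{qg}
\end{align}
For $q=S(s,s')F$ and $f=\II F$, the datum is the measure $g(s')=f(0)\delta_0+F+\frac z2f$. We use $\|\cdot\|_{L^1}$ also for the total variation.

The system \eqref{g}--\eqref{qg} makes sense for any complex $p=p_0e^s$ and $\alpha=\alpha_0e^{s/2}$. We use it when $\Re p\ge0$ and $|\alpha|\le1$. Then
\begin{align}
\|q\|_{L^1}+\|q\|_{L^\infty}\lesssim\|g\|_{L^1},\qquad |\Pi|+|\partial_z\Pi|\lesssim e^{-z^2/5}\|g\|_{L^1}.
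\label{Pi}
\end{align}
Schur's test on the part $z'\ge1$ of \eqref{qg} gives $\|\jb zq\|\lesssim|g|_\diamond:=\|g\|_{L^1}+\|\varrho g\|$. Hence, for $0\le\alpha\le1$,
\begin{align}
\nw q\lesssim|g|_\diamond,\qquad \jb z|\Pi|\lesssim e^{-z^2/4}\|g\|_{L^1}.
\label{dia}
\end{align}

Let $T(s,s')$ be the propagator of \eqref{g} without the terms containing $\Pi$ and $q$. Then
\begin{align}
g(s)=T(s,s')g(s')+\int_{s'}^sT(s,r)\Big(B\,\Pi(r,0)\delta_0+B\frac z2\Pi-\alpha q\Big)dr .
\label{Duh}
\end{align}
By Kato's inequality and the formula for the Robin heat kernel, the kernel of $T$ is bounded by a constant times \eqref{ker} when $\theta\le1$. In particular, for $\theta\le1$,
\begin{align}
\|T\|_{L^1\to L^1}\lesssim1,\qquad \|T\delta_0\|\lesssim\theta^{-1/4},\qquad \|zT\delta_0\|\lesssim\theta^{1/4}.
\label{T}
\end{align}
Gronwall's inequality now gives, for all $\theta$,
\begin{align}
\|g(s)\|_{L^1}\lesssim\exp\Big(C\int_{s'}^s(1+|B|)\,dr\Big)\|g(s')\|_{L^1}.
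\label{crude}
\end{align}

When $p=iK$ and $0\le\alpha\le1$, the operator $T$ is a contraction for $\|\cdot\|$, by the energy identity. Let $H=\int_0^\infty e^{-z}|\Psi|\,dz$, so that $H\lesssim\|g\|_{L^1}$ and $|\Pi|\lesssim e^{-z^2/5}H$. Since $\int\alpha\,dr\le2$, we obtain from \eqref{dia}--\eqref{T} that
\begin{align}
\nw{S(s,s')F}\lesssim\|F\|+\int_{s'}^s|B|H\,dr .
\label{H}
\end{align}

\subsection{The main linear estimate}

\begin{theorem}[\bf Loss of radius for the linearized flow]\label{thm:lin}
There is a universal constant $C_\sharp$ such that, with $R(t)=C_\sharp(\nu t^7)^{1/8}$ and
\[
\GG=\jb{K-K'}^{1/3}\,e^{-\theta}\Big(\frac{\jb{K'}}{\jb K}\Big)^{11}e^{|k|(R(t)-R(t'))},
\]
we have, for all $k$ and $0\le s'<s$,
\[
\nw{S(s,s')F}\lesssim\GG\|F\|,\qquad \ns{S(s,s')F}\lesssim\big(\theta^{-1/2}+\jb K^{1/2}\big)\GG\|F\|.
\]
\end{theorem}

\section{A priori estimates}\label{sec:3}

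By complex conjugation we may assume that $k\ge0$. We write $q(s)=S(s,s')F$.

\subsection{Bounds for short times and low frequencies}

\begin{lemma}[\bf Parabolic bounds]\label{lem:A}
If $\theta\le1/\jb{K'}$, then $\nw{q(s)}\lesssim\|F\|$. If $K\le K_0$, then $\nw{q(s)}\le C(K_0)e^{-\theta}\|F\|$. Finally,
\begin{align}
\ns{q(s)}\lesssim h^{-1/2}\nw{q(s-h)},\qquad 0<h\le\min(\theta,1/\jb K).
\label{smooth}
\end{align}
\end{lemma}

\begin{proof}
The operator $\BB$ is bounded for $\|\cdot\|$ and for $[\cdot]$, uniformly in $\alpha\ge0$. Indeed, $|\Psi|\lesssim\|q\|$, $|\partial_z\Psi|\le2\|q\|_{L^\infty}$, and $\alpha\Pi/2$ is an average of left translates of $\Phi'\Psi$. Let $h\le1/\jb{K(s-h)}$ and $\tilde q=q(s)\exp\int_{s-h}^s\alpha^2dr$. Duhamel's formula and \eqref{heat} give
\[
\|\tilde q\|+h^{1/2}\|\partial_z\tilde q\|\lesssim\|q(s-h)\|,\qquad [\tilde q]+h^{1/2}[\partial_z\tilde q]\lesssim[q(s-h)].
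\]
With \eqref{elem} this proves the first claim. Since $\alpha\exp(-\int_{s-h}^s\alpha^2)\lesssim h^{-1/2}$, it also proves \eqref{smooth}. If $K\le K_0$, then $\alpha\le K_0$ and $\int K\,dr\le K_0$, so that $\|q(s)\|\lesssim e^{CK_0}e^{-\theta}\|F\|$. The first bound displayed above upgrades this to the weak norm.
\end{proof}

We can restart the evolution at any time $r$, because $q(s)=S(s,r)\Omega(r)$. If $r-s'\ge1/2$, then by \eqref{elem} and \eqref{smooth} this costs a factor $C\jb{K(r)}^{1/2}$.

\subsection{Bounds from concavity}

\begin{lemma}[\bf Gevrey growth]\label{lem:C}
For all $k$ and $s'\le s$,
\[
\nw{q(s)}\lesssim\jb{K-K'}^{1/3}\exp\Big(C\int_{s'}^s|K|^{2/3}dr\Big)\|F\|.
\]
\end{lemma}

\begin{proof}
It suffices to treat $\theta\le1$. Otherwise we cut $[s',s]$ into pieces with lengths in $[1/2,1]$, and treat all the pieces on which $K\le1$ at once by Lemma~\ref{lem:A}. On each remaining piece the exponential absorbs the cost of restarting. By Lemma~\ref{lem:A} we may also assume that $K\theta\ge1$. With $K=K(s)$, fix
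\[
\mu=\max(K^{1/3},\theta^{-1/2}),\qquad \rho=\mu K^{-1/2}\le1,\qquad Z=\rho^{-1/3},\qquad z_\flat=\min(\max(z,\rho),Z).
\]
We split $q=q^i+q^b$, and attach $\Omega^i,\Psi^i,\Omega^b,\Psi^b$ to the two parts by \eqref{diag}. The interior part $q^i=\II\Omega^i$ solves
\[
\partial_r\Omega^i+iK\Phi\Omega^i-iK\Phi''(\Psi^i+\Psi^b)=(\LL+\tfrac12-\alpha^2)\Omega^i,\qquad \Omega^i|_{z=0}=0,\qquad\Omega^i(s')=F.
\]
The wall part vanishes at time $s'$ and solves
\[
\partial_rq^b+iK\big(\Phi q^b-\II(\Phi'q^b)\big)=(\LL-\alpha^2)q^b,\qquad q^b|_{z=0}=b:=-q^i|_{z=0}.
\]
Then $\partial_r\Omega^b+iK\Phi\Omega^b=(\LL+\frac12-\alpha^2)\Omega^b$, so the sum solves the linear part of \eqref{Om}.

\emph{The interior part.} Let $E=\|z_\flat^{-1/2}\Omega^i\|$. Then $\|\jb z\Omega^i\|_{L^1}\lesssim E$, and so $|b|\lesssim E$ and $|\Psi^i|\lesssim zE$. We test the equation with $z_\flat^{-1}e^{z^2/4}\overline{\Omega^i}$. The right side contributes at most $C\rho^{-2}E^2\le C\mu^2E^2$. Since $\Phi''e^{z^2/4}$ is a multiple of $z$ and $\int\Psi^i\overline{\Omega^i}\,dz$ is real, the term with $\Psi^i$ contributes at most
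\[
K\int_0^\infty\Big|\frac z{z_\flat}-1\Big||\Psi^i||\Omega^i|\,dz\lesssim KE\Big(\int_0^\rho z|\Omega^i|\,dz+\int_Z^\infty z^2|\Omega^i|\,dz\Big)\lesssim K\rho^2E^2=\mu^2E^2 .
\]
As $|\Psi^b|\le\|q^b\|_{L^1}$, we arrive at
\begin{align}
\partial_rE\le C\mu^2E+CK\|q^b\|_{L^1}.
\label{E}
\end{align}

\emph{The wall part.} For a large constant $M$, let
\[
w(r)=e^{2M^2\mu^2(r-s')},\qquad \mu_1=(M^2\mu^2+\alpha(s')^2)^{1/2},\qquad b_*=\sup_{[s',s]}|b|/w.
\]
Kato's inequality gives $(\partial_r-\LL+\alpha^2)|q^b|\le K\int_z^\infty|q^b|$. Since $K\le\mu^3$, the function $we^{-\mu_1z}$ is a supersolution. Thus
\begin{align}
|q^b|\le b_*we^{-\mu_1z}.
\label{qb}
\end{align}
Inserting this in \eqref{E} gives $\sup(E/w)\le E(s')+CM^{-3}b_*$. For large $M$ the coupled system is therefore solved by a contraction in $b$, and $b_*+\sup(E/w)\lesssim E(s')$.

For $z\le1$, apply the interior gradient estimate for the heat equation on a parabolic cylinder of radius $z/2$, with $q^b$ extended by zero to $r<s'$. By \eqref{qb},
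\[
z|\partial_zq^b|+\alpha z|q^b|\lesssim b_*w\big(1+\alpha^2z^2+Kz^3+Kz^2/\mu_1\big)e^{-\mu_1z/2}\lesssim b_*w .
\]
For $z\ge1$, the maximum principle and $(\LL+\frac12)\Phi'=0$ give $|\Omega^b|\lesssim b_*w\Phi'$. Hence $\nw{q^b}\lesssim b_*w$. Altogether,
\[
\nw{q(s)}\lesssim Z^{1/2}E(s)+b_*w(s)\lesssim(Z/\rho)^{1/2}w(s)\|F\|.
\]
It remains to note that $(Z/\rho)^{1/2}=(K/\mu^2)^{1/3}\le(K\theta)^{1/3}$ and $\mu^2\theta\le1+K^{2/3}\theta$.
\end{proof}

\subsection{Bounds below the neutral curve}

\begin{lemma}[\bf Decay of long waves]\label{lem:D}
There are constants $c_0\in(0,1)$ and $K_0\ge1$ such that if $K'\ge K_0$ and $A(s)\le c_0$, then $\nw{q(s)}\lesssim e^{-12\theta}\|F\|$.
\end{lemma}

\begin{proof}
\emph{Step 1: a scalar estimate.} Multiplying \eqref{g} by $e^{z^2/8}$ leads to problems of the form
\[
\partial_rG+iK\Phi G=\partial_z^2G-\Big(\frac{z^2}{16}+\frac34+\alpha^2\Big)G+f_1+f_2,\qquad(\partial_z+\alpha)G|_{z=0}=-h .
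\]
Let $\zeta$ be either $\zeta_1=1$ or $\zeta_2=K^{-1/6}+\eta K^{1/6}\varrho$, where $\eta\in(0,1]$ is chosen below. In both cases $|\partial_r\zeta|\le\zeta$ and $|\partial_z\zeta|\le\eta K^{1/3}\zeta\mathbf 1_{z\le1}$. We assume that $|f_2|\le h_1e^{-z^2/8}$, with $h_1=0$ if $\zeta=\zeta_2$. Set
\[
D'=\|\zeta\partial_zG\|_{L^2}^2+\|\jb z\zeta G\|_{L^2}^2,\qquad D''=K^{2/3}\|\jb ze^{-z^2/8}\zeta G\|_{L^2}^2,\qquad D=D'+D''.
\]
We claim that for small $\eta$ and large $K$ there is a functional $E\approx\|\zeta G\|_{L^2}^2$ with
\begin{align}
\partial_rE+cD\lesssim K^{-1/3}\zeta(0)^2|h|^2+K^{-2/3}h_1^2+\|\zeta f_1\|_{L^2}E^{1/2}.
\label{hypo}
\end{align}

Let $d=K^{-1/3}$. Splitting at $z^2=\log K$, and using the trace inequality on $(0,d)$, we find
\begin{align}
\|\zeta G\|_{L^2}^2\lesssim D/\log K,\qquad \zeta(0)^2|G(0)|^2\lesssim dD .
\label{coer}
\end{align}
Put $\mathcal F=\|\zeta f_1\|_{L^2}\|\zeta G\|_{L^2}+h_1dD^{1/2}$. The energy identity gives
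\begin{align}
\tfrac12\partial_r\|\zeta G\|_{L^2}^2+cD'\lesssim\big(\eta+1/\log K\big)D+\zeta(0)|h|(dD)^{1/2}+\mathcal F .
\label{en}
\end{align}
To recover $D''$, we define
\[
\mathcal M=\Im\int\chi\zeta^2\,G(z)\overline{G(\tilde z)}\,dz,\qquad \tilde z=z+d(1+z)^2,\qquad \chi=\min\big(z/d,\,1,\,(1+\log K-z)_+\big).
\]
On the support of $\chi$, the functions $\zeta$ and $\Phi'$ vary by bounded factors on $[z,\tilde z]$, and $1\le\partial_z\tilde z\le2$. In particular $|\mathcal M|\lesssim\|\zeta G\|_{L^2}^2$. The transport term contributes to $\partial_r\mathcal M$ the amount
\[
K\int\chi\zeta^2\big(\Phi(\tilde z)-\Phi(z)\big)\Re\big(G(z)\overline{G(\tilde z)}\big)\,dz .
\]
Here $\Phi(\tilde z)-\Phi(z)\approx d\jb z^2e^{-z^2/4}$, and
\[
2\Re\big(G(z)\overline{G(\tilde z)}\big)\ge|G(z)|^2-(\tilde z-z)\int_z^{\tilde z}|\partial_zG|^2 .
\]
As $Kd^3=1$, this amount is at least $cD''-CD'$. The part of $D''$ with $z>\log K$ is bounded by $CD'$, and the part with $z<d$ is recovered from $\int_0^d|G|^2\lesssim\int_d^{2d}|G|^2+d^2\int_0^{2d}|\partial_zG|^2$.

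We integrate the diffusion terms once by parts. There are no boundary terms, and $|\partial_z(\chi\zeta^2)|\lesssim\zeta^2(1+d^{-1}\mathbf 1_{z\le1})$. So these terms are $O(D'+(D'D'')^{1/2})$. The potential, and the time derivatives of $\chi\zeta^2$ and $\tilde z$, give $O(D')$. Thus
\[
\partial_r\mathcal M\ge cD''-CD'-C\mathcal F,
\]
with constants independent of $\eta$. Take $E=\frac12\|\zeta G\|_{L^2}^2-c'\mathcal M$ with $c'$ small. Then fix $\eta$ small and take $K$ large. Together with \eqref{en}, this proves \eqref{hypo}.

\emph{Step 2: the feedback through $\Pi$.} Let $f=\II F$. Let $\chi_0(r)$ be a smooth cutoff, equal to $1$ for $r-s'\le K'^{-2/3}$ and to $0$ for $r-s'\ge2K'^{-2/3}$. It can be chosen so that $|\partial_r\chi_0|\lesssim\varpi$, where $\varpi=K'^{2/3}\mathbf 1_{r-s'\le2K'^{-2/3}}$. We write $g=g^0+g^1+g^2$ as follows.
\begin{itemize}
\item $g^0=f(0)\chi_0T(r,s')\delta_0$.
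\item $g^1$ has the datum $F+\frac z2f$, the source $B\frac z2\Pi-\alpha q$, and $h=0$.
\item $g^2$ has zero datum, the source $-f(0)(\partial_r\chi_0)T(r,s')\delta_0$, and $h=B\Pi(r,0)$.
\end{itemize}
Apply \eqref{hypo} to $e^{z^2/8}g^j$ with the weight $\zeta_j$, for $j=1,2$, and let $E,D$ now denote the sums. We have $\|(\jb z\zeta_j)^{-1}\|_{L^2}\lesssim1$ and $\varrho\lesssim\zeta_j$. Hence, by \eqref{T},
\[
|g|_\diamond\lesssim E^{1/2}+\chi_0\|F\|,\qquad K^{2/3}\|g\|_{L^1}^2\lesssim D+\varpi\|F\|^2,\qquad \|\zeta_2(\partial_r\chi_0)T\delta_0\|\lesssim\varpi .
\]
We treat $B\frac z2\Pi$ as the term $f_2$. Since $|B|\le c_0K^{2/3}$, \eqref{dia} gives $|h|+h_1\lesssim c_0K^{2/3}\|g\|_{L^1}$. Also $\zeta_2(0)^2=K^{-1/3}$ and $\|\alpha q\|\lesssim|g|_\diamond$. Therefore
\[
\partial_rE+cD\lesssim c_0^2D+E+\varpi(E+\|F\|^2).
\]
Choose $c_0$ small and $K_0$ large. By \eqref{coer}, we get $\partial_rE+24E\lesssim\varpi(E+\|F\|^2)$. Since $\int\varpi\,dr\le2$ and $E(s')\lesssim\|F\|^2$, the lemma follows from \eqref{dia}.
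\end{proof}

\subsection{Conclusion of the a priori estimates}

\begin{proof}[Proof of Theorem~\ref{thm:lin}]
By \eqref{smooth} it suffices to bound the weak norm. Note that $A=K^{4/3}(\nu/t)^{1/2}$ is a multiple of $e^{5s/6}$.

Assume first that $A(s)\le c_0$. If $K\le eK_0$ we use Lemma~\ref{lem:A}, and if $K'\ge K_0$ we use Lemma~\ref{lem:D}. Otherwise we use both, and restart when $K=eK_0$. In each case
\begin{align}
\nw{q(s)}\lesssim e^{-\theta}(\jb{K'}/\jb K)^{11}\|F\|.
\label{low}
\end{align}

Now assume that $A(s)>c_0$, and define $s_1\in\mathbb R$ by $A(s_1)=c_0$. After time $s_1-1$ we have $A\gtrsim1$, and so
\[
1\lesssim K^{2/3}\lesssim K(\nu/t)^{1/8}=k(\nu t^7)^{1/8}.
\]
For large $C_\sharp$, the rate $k\,\partial_sR$ thus exceeds any fixed multiple of $1+K^{2/3}$. If $s'\ge s_1-1$, Lemma~\ref{lem:C} gives the result. If $s'<s_1-1$, we use \eqref{low} up to time $s_1-1/2$ and Lemma~\ref{lem:C} afterwards. The second interval has length at least $1/2$, so the exponential absorbs the cost of restarting.
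\end{proof}

\section{Existence and convergence}\label{sec:4}

In this section the constants may depend on $\tau_0$ and $\gamma$. We work on the interval where $R(t)\le\tau_0/4$, which defines $c_*$. For $\nu=0$ this interval is $[1,\infty)$.

\subsection{Construction of the solutions}
Let $j(s)=1+s^{-1/2-\gamma}$ and
\[
\tau(s)=\tau_0-R(t)-c_1\int_0^sj(r)e^{-r/20}dr,\qquad\text{where}\quad c_1\int_0^\infty j(r)e^{-r/20}dr=\frac{\tau_0}4 .
\]
Thus $\tau\ge\tau_0/2$. For $N\in\{3,10\}$, set $W_N=t\jb K^Ne^{\tau(s)|k|}$ and $\tn q=\jb K\nw q+j^{-1}\ns q$. Define
\[
\|q\|_{X_N}=\Big\|\sup_s\frac{W_N\tn q}{\min(\jb K^{4/3},t^{7/5})}\Big\|_{L^2_k},\qquad \|F\|_{Y_N}=\Big\|\sup_s\frac{t^{1/20}W_N\|F\|}{j}\Big\|_{L^2_k}.
\]
Elements of $X_N$ are required to vanish at $z=0$ and to obey $q(-k)=\overline{q(k)}$.

\begin{lemma}[\bf Analytic estimates]\label{lem:X}
Let $\Omega_0=(\partial_z-\alpha)\hat u_0$. Uniformly in $\nu\in[0,1]$,
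\[
\|S(s,0)\Omega_0\|_{X_N}\lesssim\eps,\qquad \Big\|\int_0^sS(s,s')F(s')\,ds'\Big\|_{X_N}\lesssim\|F\|_{Y_N},\qquad \|Q(q_1,q_2)\|_{Y_N}\lesssim\|q_1\|_{X_N}\|q_2\|_{X_N}.
\]
\end{lemma}

\begin{proof}
Let $\sigma=t^{-21/20}$ and $V=\int_{s'}^sj|K|\,dr\ge|K-K'|$. Theorem~\ref{thm:lin} gives
\begin{align}
W_N(s)\tn{S(s,s')F}\lesssim\Big(\jb{K'}+\frac{\theta^{-1/2}}{j(s)}\Big)\jb{K-K'}^{1/3}e^{-c_1\sigma V}\,W_N(s')\|F\|.
\label{WS}
\end{align}
We have $\jb{K-K'}^{1/3}e^{-c_1\sigma V}\lesssim\min(\jb K,\sigma^{-1})^{1/3}$. As $\|\Omega_0\|\lesssim\jb k\|\partial_z\hat u_0\|$, the first estimate follows.

For the second, we integrate the factor in \eqref{WS} against $j(s')e^{-s'/20}ds'$. Note that
\[
\int_0^s\Big(1+\frac{\theta^{-1/2}}{j(s)}\Big)j(s')e^{-s'/20}ds'\lesssim1 .
\]
So the integral is $O(\jb K^{4/3})$. Since $|K'|j(s')\,ds'=|dV|$, it is also at most
\[
C\sigma^{-1/3}+C\int_0^\infty\jb V^{1/3}e^{-c_1\sigma V}dV\lesssim\sigma^{-4/3}=t^{7/5}.
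\]

For the third, let $n=\min(|l|,|k-l|)$. Then $W_N(k)\lesssim t^{-1}\jb{nt}^{-N}W_N(l)W_N(k-l)$. In \eqref{bil} we use the bound $\jb{nt}^{4/3}$ for the factor with the lower frequency, and $t^{7/5}$ for the other one. The resulting multiplier is
\[
t^{9/20}\jb{nt}^{4/3-N}\le n^{-9/20}\jb n^{-1}.
\]
It is square integrable in $n$, so the Young and Cauchy-Schwarz inequalities conclude the proof.
\end{proof}

For small $\eps$, the contraction principle gives a solution $q^\nu$ of \eqref{q} with $\|q^\nu\|_{X_{10}}\lesssim\eps$. For $\nu=0$ this is the global Prandtl solution. For $\nu>0$, the energy estimate for the heat equation shows that $\|\Omega\|$ is locally square integrable in time, with values in $L^2_k$. Moreover $\int(|\partial_z\Psi|^2+\alpha^2|\Psi|^2)\,dz=\int|q|^2dz$. So we have constructed the solution of \eqref{NS} in the energy class. The Cauchy-Schwarz inequality in $k$ yields
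\begin{align}
\int\jb k^m\jb K\,\nw{q(s,k)}\,dk\le C_mt^{-3/2}\|q\|_{X_3},
\label{L1k}
\end{align}
which proves \eqref{decay}.

\subsection{The inviscid limit}
Let $\BB_0,\II_0,Q_0,\Psi_0$ denote the objects defined with $\nu=0$. We need one more bound on $q^0$. By \eqref{heat}, the inequality $\|\jb zf\|\lesssim[f]$, and H\"older's inequality,
\[
\|\jb z^{2\gamma}\varrho\,\partial_z^2e^{\theta\LL}f\|\lesssim\theta^{-1/2-\gamma}[f],\qquad\theta\le2 .
\]
We apply this in Duhamel's formula for $(\partial_s-\LL)q^0=\II_0Q_0(q^0,q^0)-iK\BB_0q^0$. We start at time $0$ if $s\le2$, and at time $s-1$ otherwise. This gives
\begin{align}
\Big\|\sup_sj^{-1}W_{10}\jb K^{-4/3}\|\jb z^{2\gamma}\varrho\,\partial_z^2q^0\|\Big\|_{L^2_k}\lesssim\eps .
\label{extra}
\end{align}

Now fix $\nu>0$. The function $q^0$ solves \eqref{q} with $Q(q^0,q^0)$ replaced by $Q(q^0,q^0)+\mathcal E$, where
\[
\mathcal E=(Q_0-Q)(q^0,q^0)-\alpha\II_0Q_0(q^0,q^0)+(\partial_z-\alpha)\big(iK(\BB-\BB_0)q^0+\alpha^2q^0\big).
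\]
The two vorticities attached to $q^0$ differ by $\alpha q^0$. The two stream functions obey
\[
|\Psi-\Psi_0|\lesssim\min(\alpha z,1)\,\varrho\,[q^0],\qquad|\partial_z(\Psi-\Psi_0)|=\alpha|\Psi|\lesssim\alpha\varrho\,[q^0].
\]
Recall that $\alpha=(\nu/t)^{1/2}|K|$. The last two terms of $\mathcal E$ are therefore bounded in $\|\cdot\|$ by
\[
C(\nu/t)^{1/2}\jb K^3\big(\|Q_0(q^0,q^0)\|+[\partial_zq^0]\big).
\]
So they are $O(\eps\sqrt\nu)$ in $Y_3$. In $Q_0-Q$, the product of $\Psi-\Psi_0$ and $\partial_z^2q^0$ is estimated by $\min(\alpha z,1)\le\nu^\gamma\jb K\jb z^{2\gamma}$ and \eqref{extra}. Every other product contains a full factor $\alpha$, and is estimated as in \eqref{bil}. Each factor loses at most $\jb K^4$, while $W_{10}=\jb K^7W_3$. The proof of Lemma~\ref{lem:X} then gives $\|\mathcal E\|_{Y_3}\lesssim\eps\nu^\gamma$.

Also $q^0$ has size $O(\eps)$ in the space $X_3$ defined with $\nu$. By Lemma~\ref{lem:X},
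\[
\|q^\nu-q^0\|_{X_3}\lesssim\eps\|q^\nu-q^0\|_{X_3}+\eps\nu^\gamma ,
\]
and so $\|q^\nu-q^0\|_{X_3}\lesssim\eps\nu^\gamma$. The Fourier transform of $u^\nu-u^P$ is $q^\nu-q^0-\alpha\Psi^\nu$, and $|\hat v^\nu|=\alpha|\Psi^\nu|\lesssim\sqrt\nu\,|K|\nw{q^\nu}$. Thus \eqref{conv} follows from \eqref{L1k}, and Theorem~\ref{thm:1} is proven.

\section{Instability}\label{sec:5}

\subsection{The growth rate for complex parameters}
We use two classical facts about $\Ai_1(\zeta)=\int_\zeta^\infty\Ai$ in the sector $|\arg\zeta|\le5\pi/6$.

First, $\Ai_1$ has no zeros there. Indeed, $\Ai_1(e^{i\pi/6}z)\neq0$ for $\Im z\le0$ by~\cite{Was53,Rom73}; see also \cite{CLWZ20} and \cite[Appendix A]{AH21}. The rest of the sector is obtained by conjugation.

Second, the standard expansions~\cite{Olv74} give, uniformly in this sector,
\begin{align}
-\Ai'(\zeta)/\Ai_1(\zeta)=\zeta+\zeta^{-1/2}+O(|\zeta|^{-2}),\qquad|\zeta|\to\infty .
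\label{Airy}
\end{align}

We consider \eqref{g} for complex parameters with $\Re p\ge0$ and $pB>0$. This includes the physical case $p=iK$, $\alpha>0$. Define, with the principal branch,
\[
\lambda=\sqrt\pi\,B-\pi^{-3/4}pB^{-1/2},\qquad P(s)=\Pi(s,0).
\]
In the physical case the real part of $\lambda$ does not depend on $k$:
\begin{align}
\Re\lambda=c_T(t/\nu)^{1/4},\qquad c_T=2^{-1/2}\pi^{-3/4}.
\label{TS}
\end{align}

\begin{lemma}[\bf Sharp growth]\label{lem:E}
There are universal constants $A_0,C_0$ with the following property. For each $A_1>A_0$ there are $p_*$ and $C'$ such that if $|p|\ge p_*$ and $A_0\le A\le A_1$ on $[s',s]$, then
\begin{align}
\|g(s)\|_{L^1}\le C'\exp\Big(\int_{s'}^s\big(\Re\lambda+C_0|\alpha|^{-2}\big)dr\Big)\|g(s')\|_{L^1}.
\label{up}
\end{align}
If moreover $p>0$, $g(s')\ge0$, and $s\ge s'+1$, then
\begin{align}
P(s)\ge\exp\Big(\int_{s'+1}^s\big(\lambda-C_0|\alpha|^{-2}\big)dr\Big)\min_{[s',s'+1]}P .
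\label{down}
\end{align}
\end{lemma}

\begin{proof}
We work on short windows. At the initial time $s_0$ of a window, set
\[
d=(|p|/\sqrt\pi)^{-1/3},\qquad e^{i\varphi}=p/|p|,\qquad b=\sqrt\pi\,d^2B=\pi^{5/6}Ae^{-i\varphi}.
\]
Then $d^2\lambda=b-e^{i\varphi}b^{-1/2}$ and $d^2|\alpha|^{-2}=\pi^2|b|^{-2}$. The window is $s=s_0+d^2\vartheta$ with $0\le\vartheta\le\Theta$.

\emph{Step 1: the limiting equation.} Fix $\Theta$. Take a sequence of windows with $d\to0$, along which $\varphi$ and $b$ converge. Then $\alpha\to0$. Let $G$ solve
\[
\partial_\vartheta G+e^{i\varphi}yG=\partial_y^2G,\qquad\partial_yG|_{y=0}=0,\qquad G|_{\vartheta=0}=\delta_0,
\]
and let $J(\vartheta)=\int_0^\infty G\,dy$, so that $|J|\le1$. Write $\|\Pi\|_*=|\Pi(0)|+\|z\Pi\|_{L^1}$. We claim that for $\vartheta'<\vartheta$, in this norm,
\begin{align}
\Pi[T(\vartheta,\vartheta')\delta_0]\to\sqrt\pi\,(1-\Phi^2)\,J(\vartheta-\vartheta'),\qquad \Pi[T(\vartheta,\vartheta')f]\to0\quad\text{for }f\in L^1 .
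\label{lim}
\end{align}

In the variable $y=z/d$, the coefficients of the equation for $T$ converge locally uniformly to those of the equation for $G$. By the Gaussian bound on the kernel, $d\,(T\delta_0)(dy)\to G$ in $L^1$. For $\alpha=0$ we have $\Pi[\delta_0]=\sqrt\pi(1-\Phi^2)$. This gives the first limit.

For the second we may take $f\in C_c^\infty(0,\infty)$. Let $\mathcal P=\int p\,dr=O(d^{-1})$, with all time integrals starting at the time $\vartheta'$. Then $\int\mathcal P^2dr=O(1)$, and
\[
f\exp\Big(-\mathcal P\Phi+\Phi'^2\int\mathcal P^2dr\Big)
\]
solves the equation for $T$ with an error $O(d^{-1})$ in $L^1$. It therefore differs from $Tf$ by $O(d)$. Since $\Re\mathcal P\ge0$ and $|\mathcal P|\to\infty$, it tends to zero weakly in $L^1$, by the Riemann-Lebesgue lemma. With \eqref{Pi} this proves \eqref{lim}.

Let $\|g(s_0)\|_{L^1}=1$. By \eqref{crude} and \eqref{Pi}, the functions $z\Pi$ stay in a compact subset of $L^1$. Applying $\Pi$ to \eqref{Duh} and using \eqref{lim}, we get
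\begin{align}
P=P_0+b\,J*P+o(1),\qquad \|\Pi\|_*\lesssim1+|b|\int_0^\vartheta|P|+o(1),\qquad\|g\|_{L^1}\lesssim1+|b|\int_0^\vartheta\|\Pi\|_*+o(1).
\label{Vol}
\end{align}
Here $|P_0|\lesssim1$, the constants are universal, and the terms $o(1)$ tend to zero pointwise and boundedly on $[0,\Theta]$.

\emph{Step 2: the dispersion relation.} For $\Re\sigma>0$, the Laplace transform of $G$ is a multiple of $\Ai(e^{i\varphi/3}y+\zeta)$, with $\zeta=e^{-2i\varphi/3}\sigma$. Its derivative at $y=0$ is $-1$. Since $|\arg\zeta|\le5\pi/6$, \eqref{Airy} gives
\begin{align}
\frac1{\hat J(\sigma)}=-e^{2i\varphi/3}\frac{\Ai'(\zeta)}{\Ai_1(\zeta)}=\sigma+e^{i\varphi}\sigma^{-1/2}+O(|\sigma|^{-2}).
\label{disp}
\end{align}
The left side is bounded on bounded sets, because $\Ai_1$ has no zeros in the closed sector. So for large $|b|$, every root of $b\hat J(\sigma)=1$ with $\Re\sigma>0$ is large. By \eqref{disp}, it equals $b-e^{i\varphi}b^{-1/2}+O(|b|^{-2})$. Set
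\[
\sigma_\pm=\Re\big(b-e^{i\varphi}b^{-1/2}\big)\pm C|b|^{-2}=|b|\cos\varphi-|b|^{-1/2}\cos(3\varphi/2)\pm C|b|^{-2}.
\]
Choose $C$, and then $A_0$, large. Then $\sigma_\pm>0$, and there is no root with $\Re\sigma\ge\sigma_+$. Moreover $b\hat J(\sigma_-)>1$ when $\varphi=0$. We take $C_0=C+1$, and increase $A_0$ so that $\lambda>C_0|\alpha|^{-2}$ when $\varphi=0$.

\emph{Step 3: the upper bound.} The Paley-Wiener theorem states that a kernel $a\in L^1(\mathbb R_+)$ with $\hat a\ne1$ on $\{\Re\sigma\ge0\}$ has its resolvent in $L^1(\mathbb R_+)$; see \cite[Chapter 2]{GLS90}. We apply it to $a=bJe^{-\sigma_+\vartheta}$. By compactness in $(\varphi,b)$, the norm of the resolvent is bounded in terms of $A_1$. Then \eqref{Vol} gives
\[
\limsup\|g(s_0+d^2\Theta)\|_{L^1}\le C(A_1)e^{\sigma_+\Theta},
\]
with $C(A_1)$ independent of $\Theta$. Fix $\Theta$ so that $2C(A_1)\le e^{\Theta|b|^{-2}}$ for all admissible $b$. The sequence of windows was arbitrary. Hence, for large $p_*$, \eqref{up} holds on each window with constant $1$. We multiply these bounds, and use \eqref{crude} on the last incomplete window.

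\emph{Step 4: the lower bound.} If $p>0$, then $B>0$ and $\alpha<0$. All the kernels in \eqref{diag}, \eqref{qg}, and \eqref{Duh} are then nonnegative. So $g\ge0$, and on a window ending at $s$,
\[
P(s)\ge\int_{s_0}^s\kappa(s,r)P(r)\,dr,\qquad\kappa(s,r)=B(r)\,\Pi[T(s,r)\delta_0](0)\ge0 .
\]
Choose $\Theta$ so that $b\int_0^\Theta Je^{-\sigma_-\vartheta}d\vartheta>1$ for all admissible $b$. Let $e(s)$ denote the right side of \eqref{down}, which we may assume to be positive. By \eqref{lim}, for large $p_*$ we have $\int_{s_0}^s\kappa(s,r)e(r)\,dr>e(s)$. Also $P\ge e$ on $[s',s'+1]$. So there is no first time after which $P$ drops below $e$.
\end{proof}

\subsection{Excitation of the unstable wave}
Let $L$ be a large universal constant, fixed below. Let $\Lambda$ be large in terms of $L$ and $\tau_0$, and set
\[
\xi=\frac t{\tau_0\Lambda},\qquad s_L=\log(L\tau_0\Lambda).
\]
In this subsection the constants are independent of $L$, $\Lambda$, and $\tau_0$. We solve \eqref{g} with the datum $g|_{s=0}=e^{-z^2/4}$.

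\begin{lemma}[\bf Growth from the initial time]\label{lem:F}
There are $\nu\approx\tau_0\Lambda^{-7}$ and $k_0\in[\Lambda^2/\tau_0,2\Lambda^2/\tau_0]$ such that
\[
\int_{k_0}^{k_0+1}|P(s_L,k)|\,dk\ge\exp\Big(\int_0^{s_L}c_T(t/\nu)^{1/4}ds-C\Lambda^2\Big).
\]
\end{lemma}

\begin{proof}
Let $\beta\in[1,2]$ and $\mathcal D=\{w\colon1\le|w|\le2,\ \Re w\ge0\}$. For $w\in\mathcal D$ take
\[
p=w\Lambda^3\xi,\qquad\alpha=-\beta w^{-2}\Lambda^{-1}\xi^{1/2},\qquad B=\beta w^{-1}\Lambda^2\xi^{3/2}.
\]
Then $pB>0$ and $A\approx\xi^{5/6}$. For $w=i\rho$ these are the physical parameters with
\begin{align}
k=\rho\Lambda^2/\tau_0,\qquad\nu=\beta^2\rho^{-6}\tau_0\Lambda^{-7}.
\label{phys}
\end{align}
The function
\[
f(w)=P(s_L)\exp\Big(-\int_0^{s_L}\lambda\,ds\Big)
\]
is holomorphic near $\mathcal D$. Fix $\xi_0$ so that $A\ge A_0$ for $\xi\ge\xi_0$. We have
\[
\int_{\xi\le e\xi_0}(1+|B|+|\lambda|)\,ds+\int_{\xi\ge\xi_0}|\alpha|^{-2}ds\lesssim\Lambda^2 .
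\]
By \eqref{crude} and \eqref{up}, it follows that $|f|\le e^{C\Lambda^2}$ on $\mathcal D$.

At $w=3/2$ we have $p>0$ and $g\ge0$. In the variables $(t,y)$,
\[
\partial_tg-\partial_y^2g+t^{-1}\big(2+p\,y/\sqrt t\big)g\ge0 .
\]
On $0<y<\ell:=(\tau_0/\Lambda)^{1/2}$ we compare $g$ with the subsolution
\[
\tfrac12\sin(\pi y/\ell)\exp\Big(-\int_1^t\big(\pi^2\ell^{-2}+2\bar t^{\,-1}+p\ell\,\bar t^{\,-3/2}\big)d\bar t\Big).
\]
For $\xi\le e\xi_0$ the exponent is $O(\Lambda^2)$. Since $P\gtrsim\int_0^1g\,dz$, we get $P\ge e^{-C\Lambda^2}$ for $\xi_0\le\xi\le e\xi_0$. Now \eqref{down} gives $f(3/2)\ge e^{-C\Lambda^2}$.

The function $\log|f|$ is subharmonic. Seen from $3/2$, the harmonic measure of $\mathcal D$ has a positive bounded density on the segment $i[5/4,7/4]$. The two bounds on $f$ and Jensen's inequality therefore imply
\[
\int_{5/4}^{7/4}|f(i\rho)|\,d\rho\ge e^{-C\Lambda^2}.
\]
We integrate this in $\beta$, and change variables from $(\rho,\beta)$ to $(\rho,\beta^2\rho^{-6})$. By Fubini's theorem, the same bound holds along some curve on which $\nu$ in \eqref{phys} is constant. It then holds for the integral in $k$ over some unit interval. By \eqref{TS}, this is the claim.
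\end{proof}

Fix these $\nu$ and $k_0$. For a large universal constant $C_1$, define
\[
\Gamma(s)=\int_0^sc_T(t/\nu)^{1/4}\Big(1+\frac{C_1}{1+\xi}\Big)dr,\qquad\text{so that}\quad\Gamma'\approx\Lambda^2\xi^{1/4}.
\]
For physical parameters, $|B|=(t/\nu)^{1/4}A^{3/2}$ and $\alpha^{-2}=(t/\nu)^{1/4}A^{-3/2}$. If $|k|\ge k_0/2$, then $A\gtrsim\xi^{5/6}$. So we can choose $C_1$ such that, for all these $k$, the rate $\Gamma'$ exceeds the rate in \eqref{crude} when $A\le A_0$, and the rate in \eqref{up} when $A\ge A_0$.

The term with $C_1$ adds $O(\Lambda^2)$ to $\Gamma(s_L)$, while $\Gamma(s_L)\gtrsim L^{1/4}\Lambda^2$. Let $h(s)=\int_{k_0}^{k_0+1}H(s,k)\,dk$, with $H$ as in \eqref{H}. Since $H\gtrsim|P|$, Lemma~\ref{lem:F} allows us to fix $L$ so that
\begin{align}
h(s_L)e^{-2\Gamma(s_L)/3}\ge e^{6\Lambda^2}.
\label{big}
\end{align}

\subsection{Nonlinear instability}
From now on the constants may depend on $L$ and $\tau_0$.

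\begin{lemma}[\bf Growth of all the modes]\label{lem:G}
There is a constant $M$ such that for $0\le s'\le s\le s_L$ and all $k$,
\[
\nw{S(s,s')F}\lesssim\jb{K-K'}^{1/3}e^{n_0(k)(\Gamma(s)-\Gamma(s'))}\|F\|,\qquad n_0(k)=1+\frac{|k|}{40k_0}+M\operatorname{dist}\Big(\frac k{k_0},\mathbb Z\Big).
\]
\end{lemma}

\begin{proof}
We have $|K|^{2/3}\lesssim(|k|/k_0)^{2/3}\Gamma'$. So Lemma~\ref{lem:C} gives the bound for $|k|\ge Nk_0$ and for $|k|\le k_0/2$, provided $N$ and $M$ are large. In the remaining range $A$ is bounded, $|K|$ is large, and $|B|\lesssim\Gamma'$. There \eqref{crude} and \eqref{up} give $H\lesssim\|g\|_{L^1}\lesssim e^{\Gamma(s)-\Gamma(s')}\|F\|$, and we conclude by \eqref{H}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
\emph{The linear wave.} Let $s_*$ maximize $he^{-2\Gamma/3}$ on $[0,s_L]$. Put $h_*=h(s_*)$, $\Delta(s)=\Gamma(s_*)-\Gamma(s)$, and $t_\nu=e^{s_*}$. By \eqref{phys}, $t_\nu\le2L(\tau_0^8/\nu)^{1/7}$. By \eqref{big},
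\[
h_*e^{-2\Delta(0)/3}\ge e^{6\Lambda^2},\qquad h(s)\le h_*e^{-2\Delta(s)/3}.
\]
Since $h\lesssim e^\Gamma$, we have $\Gamma(s_*)\ge5\Lambda^2$. Hence $\xi\gtrsim1$ and $\Gamma'\approx\Lambda^2$ at time $s_*$.

Let $q_k,\Psi_k$ correspond to the solution with $g|_{s=0}=e^{-z^2/4}$. As $\int_0^\infty e^{-z}(1+z)\,dz=2$, there is $z_*>0$ with
\[
\int_{k_0}^{k_0+1}|\Psi_k(s_*,z_*)|\,dk\ge h_*(1+z_*)/2 .
\]
For $k\in[k_0,k_0+1]$ let $q^{\rm lin}=\Lambda^{-3}h_*^{-1}e^{i\phi(k)}q_k$, with $\phi$ chosen so that $\Psi^{\rm lin}(s_*,k,z_*)\ge0$. Extend $q^{\rm lin}$ by conjugation to $-k$, and by zero elsewhere. We take $\hat u_0=q^{\rm lin}|_{s=0}$. Then
\[
\|u_0\|_{\tau_0}\le Ce^{2\tau_0k_0}h_*^{-1}\le e^{-\Lambda^2}.
\]

Let $\mathfrak d=(1+|k|/k_0)\Gamma'(s)$. For $s\le s_L$,
\begin{align}
\mathfrak d\gtrsim\Lambda^{7/4},\qquad|K|\lesssim\Lambda\mathfrak d,\qquad\Lambda^{1/2}\jb K^{1/2}\lesssim\mathfrak d .
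\label{dd}
\end{align}
We now use the norm $\tn q=\mathfrak d\nw q+\Lambda^{1/2}\ns q$. By \eqref{H}, $\int_{k_0}^{k_0+1}\nw{q_k}\,dk\lesssim h_*e^{-2\Delta/3}$. For the strong norm we use \eqref{smooth} with the time lag $c\Lambda^{-3}$. For $s\le c\Lambda^{-3}$ we use instead that $q_k|_{s=0}$ is bounded in the domain of $\LL$, so that Duhamel's formula gives $\ns{q_k}\lesssim\Lambda^{3/2}$. Therefore
\begin{align}
\int\tn{q^{\rm lin}(s,k)}\,dk\lesssim\Lambda^{-1}e^{-2\Delta(s)/3},\qquad0\le s\le s_* .
\label{lin}
\end{align}

\emph{The remainder.} Let $n(k)=n_0(k)+\frac16+\frac{|k|}{40k_0}$, and
\[
\|q\|_{\mathcal R}=\sum_{i\in\mathbb Z}\ \sup_{0<s\le s_*}\int_i^{i+1}e^{n(k)\Delta(s)}\tn{q(s,k)}\,dk .
\]
Let $\|F\|_{\mathcal R'}$ be the same expression with $\|F\|$ in place of $\tn q$. We have $(n-n_0)\Gamma'\ge\mathfrak d/40$. Put $\theta_1=\min(\theta,1)$. By Lemma~\ref{lem:G}, \eqref{smooth}, and \eqref{dd}, the Duhamel operator maps $\mathcal R'$ to $\mathcal R$ with norm at most
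\[
C\sup_{s,k}\int_0^s\big(\mathfrak d+\mathfrak d^{1/2}\theta^{-1/2}\big)\jb{\Lambda\mathfrak d\theta_1}^{1/3}e^{-c\mathfrak d\theta_1}\,d\theta\lesssim\Lambda^{1/3}.
\]
Here we used that $s\lesssim\log\Lambda$, and that $\mathfrak d$ varies by a bounded factor on unit intervals in $k$. By \eqref{bil} and \eqref{dd},
\[
\|Q(q_1,q_2)(k)\|\lesssim\Lambda^{1/2}\int\tn{q_1(l)}\,\tn{q_2(k-l)}\,dl .
\]
The function $n$ is subadditive. For large $\Lambda$, and $l,l'$ in the support of $q^{\rm lin}$, it also obeys
\[
n(k+l)\le n(k)+\tfrac23,\qquad n(l+l')\le\tfrac76+\tfrac1{10}+o(1)\le\tfrac43 .
\]
By \eqref{lin}, the map
\[
q^{\rm rem}\mapsto\int_0^sS(s,s')\,Q(q^{\rm lin}+q^{\rm rem},q^{\rm lin}+q^{\rm rem})\,ds'
\]
is therefore bounded in $\mathcal R$ by $C\Lambda^{5/6}(\Lambda^{-1}+\|q^{\rm rem}\|_{\mathcal R})^2$. On the ball of radius $\Lambda^{-1}$ its Lipschitz constant is $O(\Lambda^{-1/6})$. So it has a fixed point with $\|q^{\rm rem}\|_{\mathcal R}\lesssim\Lambda^{-7/6}$, and in particular
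\begin{align}
\int\nw{q^{\rm rem}(s_*,k)}\,dk\lesssim\Lambda^{-19/6}.
\label{rem}
\end{align}
The same estimates hold when the output and one factor are measured in $L^2_k$ on each unit interval. As $q^{\rm lin}$ is bounded in $k$, they show that $q^{\rm rem}$ is square integrable in $k$. As in Section~\ref{sec:4}, $q^{\rm lin}+q^{\rm rem}$ is thus the solution of \eqref{NS} in the energy class.

\emph{The lower bound.} Let $\chi\in C_c^\infty(1/2,2)$ equal $1$ near $1$. By the choice of $z_*$ and \eqref{rem},
\[
\Big|\int\chi(k/k_0)\Psi(s_*,k,z_*)\,dk\Big|\ge\tfrac12\Lambda^{-3}(1+z_*)-C\Lambda^{-19/6}\ge\tfrac12\Lambda^{-3}z_* .
\]
The Fourier transform of $u^\nu-U$ is $\partial_z\Psi$. Hence $\|\chi(D_x/k_0)(u^\nu-U)(t_\nu)\|_{L^\infty}\ge\frac12\Lambda^{-3}$, and Bernstein's inequality gives
\[
\|\partial_x^m(u^\nu-U)(t_\nu)\|_{L^\infty}\ge c_m\Lambda^{2m-3}.
\]
By \eqref{decay}, $\|\partial_x^m(u^P-U)\|_{L^\infty}\le C_me^{-\Lambda^2}$. Since $\Lambda\approx(\tau_0/\nu)^{1/7}$, we obtain \eqref{fail} by letting $\Lambda\to\infty$.
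\end{proof}

\end{document}
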